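\documentclass[11pt, leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,mathtools,geometry,hyperref}
\hypersetup{hidelinks}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\title{The Error Term in the Sphere Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let \(E(R)\) denote the difference between the number of integer points in the three-dimensional ball of radius \(R\) and the volume of this ball. We prove that \(E(R)\ll R^{13/10+\epsilon}\), which improves Heath-Brown's exponent \(21/16\) of 1999. Using in addition the recently obtained zero-free half-plane \(\Re s>7/8\) for Dirichlet \(L\)-functions, we lower the exponent to \(535/414=1.2922\ldots\). The main new ingredient is a mean square estimate for a dual exponential sum over Farey fractions.
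\end{abstract}

\maketitle

\section{Introduction}

Counting the integer points in a large ball is one of the oldest questions in analytic number theory. The true exponent of the error term is known in every dimension from four onwards. The remaining cases are the Gauss circle problem and the sphere problem, and this paper concerns the latter. Let \(r_3(n)\) be the number of representations of \(n\) as a sum of three squares, and for \(R\geq2\) set
\[E(R)\coloneqq\sum_{0\leq n\leq R^2}r_3(n)-\frac{4\pi}{3}R^3.\]
It is conjectured that \(E(R)\ll R^{1+\epsilon}\). This would be essentially best possible, since Szeg\H o \cite{szego} showed \(E(R)=\Omega(R\sqrt{\log R})\). We do not reach the conjecture, but we prove the following.

\begin{theorem}\label{thm1}
For any \(\epsilon>0\), we have
\[E(R)\ll_\epsilon R^{13/10+\epsilon}.\]
\end{theorem}

Only published results are used in the proof of Theorem \ref{thm1}. A recent preprint of OpenAI \cite{openai} proves that no Dirichlet \(L\)-function vanishes in the half-plane \(\Re s>7/8\). With this one further input, our method gives more.

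\begin{theorem}\label{thm2}
For any \(\epsilon>0\), we have
\[E(R)\ll_\epsilon R^{535/414+\epsilon}.\]
\end{theorem}

The classical exponent \(3/2\) is due to Landau. After several improvements, Chen \cite{chen} and Vinogradov \cite{vinogradov} independently obtained \(4/3\) in 1963. Chamizo and Iwaniec \cite{ci} reached \(29/22\) by combining two arguments. They smooth the counting function, and bound the smoothed error term by exponential sums. They then remove the smoothing by writing \(r_3(n)\) in terms of the value at \(1\) of a quadratic \(L\)-function, and averaging this value over a short interval. Heath-Brown \cite{hbsphere} sharpened the second step using his large sieve for real characters \cite{hbsieve}, and obtained the exponent \(21/16=1.3125\). This is the best previous unconditional result known to us. Chamizo and Crist\'obal \cite{cc} have given improvements conditional on conjectures for real \(L\)-functions.

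In \cite{ci} and \cite{hbsphere}, the choice between exponential sums and character sums depends on the length \(H\) of the smoothing. We decompose \(E(R)\) according to two parameters: the length \(H\), and the size \(M\) of the moduli in the singular series for \(r_3(n)\). Large moduli are handled by the Weyl bound for quadratic \(L\)-functions, due to Conrey and Iwaniec \cite{conreyiwaniec} and Petrow and Young \cite{py}. For the other moduli, we apply a Vorono\"i type transformation before making any estimate. It replaces the moduli of size \(M\) by moduli of size \(Q\asymp M/H\), and leaves us with the mean square of
\[W(\rho)\approx\sum_{j\asymp H}e\Big(\frac{R^2}{4(\rho+j)}\Big)\]
over the fractions \(\rho\) with denominator at most \(Q\).

We split this mean square into diagonal and off-diagonal terms. Following an idea of Chamizo and Iwaniec, we merge two variables in the off-diagonal into their product, and apply the Cauchy--Schwarz inequality in that product. By itself, this cannot give a bound below \(R^{3/2}H^{-1/2}\), a term which also limits \cite{ci} and \cite{hbsphere}. To go further, we first regard each fraction with denominator \(q\) as a fraction with denominator \(ql\), and average over \(l\). This enlarges the diagonal, but supplies a new variable in which the off-diagonal cancels. Enlarging a family by multiples is a familiar device in work on the large sieve and on moments (see Heath-Brown \cite{hbsieve} and Li \cite{li}).

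\begin{remark}
Section \ref{secprelim} collects the facts we need about the singular series, real characters and exponential sums. Both theorems are deduced in Section \ref{secerror} from the mean square estimate, which is proved in Section \ref{secfarey}. Appendix \ref{appphase} treats the phase function arising there.
\end{remark}

\section{Preliminaries}\label{secprelim}

\subsection{Notation}
We write \(e(z)=e^{2\pi iz}\), and \(\tau(n)\) for the divisor function. The Fourier and Mellin transforms are \(\hat g(u)=\int_{\mathbb R}g(t)e(-ut)dt\) and \(\tilde g(s)=\int_0^\infty g(t)t^{s-1}dt\). The small positive number \(\epsilon\) may change from line to line, and implied constants may depend on it. We always take \(R\) to be large, and set \(x=R^2\).

Fix a smooth even function \(\eta:\mathbb R\to[0,1]\), equal to \(1\) on \([-1,1]\) and supported in \([-2,2]\). Put
\begin{equation}\label{vdef}
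V(t)=\eta(t)-\eta(2t)\quad\text{and}\quad\psi(t)=\frac{V(t)}{2\pi it}.
\end{equation}
Both are supported in \(1/2\leq|t|\leq2\). The letters \(H\) and \(M\) always denote members of \(\{1,2,4,8,\ldots\}\). Note that \(\sum_{M\leq M_0}V(t/M)=\eta(t/M_0)\) for \(t\geq1\) and \(M_0\) a power of two.

\subsection{The Singular Series}
For a rational number \(\theta=a/q\) in lowest terms, let
\[\gamma(\theta)=\frac1q\sum_{r\Mod q}e(\theta r^2),\qquad \Delta(\theta)=q^*=\begin{cases}q&\text{ if }q\text{ is odd},\\ q/2&\text{ if }q\text{ is even}.\end{cases}\]
Both functions have period \(1\), and \(\gamma(-\theta)=\overline{\gamma(\theta)}\). Write \(\varepsilon_m=1\) or \(i\) according as \(m\equiv1\) or \(3\Mod4\). For \(a>0\), Gauss's evaluation reads
\begin{equation}\label{gauss}
q^{1/2}\gamma(a/q)=\begin{cases}\varepsilon_q\big(\frac aq\big)&\text{ if }q\text{ is odd},\\ 0&\text{ if }q\equiv2\Mod4,\\ (1+i)\varepsilon_a^{-1}\big(\frac qa\big)&\text{ if }4\mid q.\end{cases}
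\end{equation}
In particular, \(|\gamma(\theta)|=\Delta(\theta)^{-1/2}\) whenever \(\gamma(\theta)\neq0\). The Landsberg--Schaar reciprocity law states that
\begin{equation}\label{recip}
\overline{\gamma(\theta)}=e(-1/8)(2\rho)^{-1/2}\gamma(\rho)\quad\text{for }\theta>0\text{ and }\rho=\frac1{4\theta}.
\end{equation}
Taking absolute values shows \(\Delta(\theta)=2\rho\Delta(\rho)\) when these Gauss sums are non-zero.

For \(n\in\mathbb Z\) and \(\Re s>1/2\), define
\[A_q(n)=\sum_{\substack{a\Mod q\\(a,q)=1}}\gamma\Big(\frac aq\Big)^3e\Big(-\frac{an}q\Big)\quad\text{and}\quad Z_n(s)=\sum_{q\geq1}\frac{A_q(n)}{(q^*)^s}.\]
The series converges absolutely, as \(A_q(n)\ll q^{-1/2}\). For \(n\geq1\), let \(\chi_n\) be the real primitive character attached to \(\mathbb Q(\sqrt{-n})\). Its conductor is at most four times the squarefree part of \(n\).

\begin{lemma}\label{lemZ}
Let \(n\geq1\). Then \(Z_n(s)\) continues holomorphically to \(\Re s>-1/2\), and \(r_3(n)=2\pi\sqrt n\,Z_n(0)\). Moreover,
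\[Z_n(s)\ll n^\epsilon|L(1+s,\chi_n)|\quad\text{for }\Re s\geq-1/2+\epsilon.\]
\end{lemma}

\begin{proof}
Both \(A_q(n)\) and \(q^*\) are multiplicative in \(q\), so \(Z_n\) has an Euler product. By (\ref{gauss}), \(\gamma(a/p^j)\) depends only on \(a\) modulo \(p\) for odd \(p\), and on \(a\) modulo \(8\) for \(p=2\). Hence if \(p^v\,\|\,n\), then \(A_{p^j}(n)=0\) for \(j>v+1\) (for \(j>v+3\) when \(p=2\)). The Euler factor at \(p\) is therefore a finite sum, and is \(\mathcal O(v+1)\) for \(\Re s\geq-1/2\). If \(p\nmid2n\), then (\ref{gauss}) gives \(A_p(n)=\chi_n(p)/p\). It follows that \(Z_n(s)\) equals \(L(1+s,\chi_n)/\zeta(2+2s)\) times a product over \(p\mid2n\), which is holomorphic and \(\mathcal O(n^\epsilon)\) for \(\Re s\geq-1/2\).

Finally, Hardy's formula \(r_3(n)=2\pi\sqrt n\sum_{q\geq1}A_q(n)\) holds with a convergent series (see Bateman \cite{bateman}). Replacing \(q^*\) by \(q\) alters only the Euler factor at \(2\), and does not alter its value at \(s=0\). So the series equals \(Z_n(0)\), by Abel's theorem for Dirichlet series.
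\end{proof}

\subsection{Real Characters}
Let \(\chi\) be a primitive character of conductor \(q>1\). The Weyl bound \cite{py}, together with the Phragm\'en--Lindel\"of principle, gives
\begin{equation}\label{weyl}
L(\sigma+it,\chi)\ll(q(1+|t|))^{1/6+\epsilon}\quad\text{for }\sigma\geq1/2.
\end{equation}
By \cite{openai}, \(L(s,\chi)\neq0\) for \(\Re s>7/8\). Littlewood's argument (as in \cite[Theorem 14.2]{titchmarsh}) then shows
\begin{equation}\label{quasi}
L(\sigma+it,\chi)\ll(q(1+|t|))^{\epsilon}\quad\text{for }\sigma\geq7/8+\epsilon.
\end{equation}
We use (\ref{quasi}) for Theorem \ref{thm2} only.

Let \(\mathcal C(U)\) be the set of real primitive characters of conductor at most \(U\). Heath-Brown \cite{hbsieve} proved that for \(U,B\geq1\) and any complex numbers \(c_b\),
\begin{equation}\label{sieve}
\sum_{\chi\in\mathcal C(U)}\Big|\sum_{b\leq B}c_b\chi(b)\Big|^2\ll(UB)^\epsilon(U+B)B\max_b|c_b|^2,
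\end{equation}
and that for fixed \(1/2\leq\sigma<1\),
\begin{equation}\label{fourth}
\sum_{\chi\in\mathcal C(U)}|L(\sigma+it,\chi)|^4\ll(U(1+|t|))^{1+\epsilon}.
\end{equation}

We now cut the singular series into the pieces
\[\mathfrak S_M(n)=\sum_{q\geq1}A_q(n)V\Big(\frac{q^*}M\Big)\qquad(n\in\mathbb Z).\]

\begin{lemma}\label{lempieces}
For \(n\geq1\), we have \(r_3(n)=2\pi\sqrt n\sum_M\mathfrak S_M(n)\) and \(\mathfrak S_M(n)\ll(nM)^\epsilon n^{1/6}M^{-1/2}\). Using (\ref{quasi}), we also have \(\mathfrak S_M(n)\ll(nM)^\epsilon M^{-1/8}\).
\end{lemma}

\begin{proof}
Mellin inversion gives
\[\mathfrak S_M(n)=\frac1{2\pi i}\int_{(1)}Z_n(s)\tilde V(s)M^sds,\]
where \(\tilde V\) is entire and decays rapidly in vertical strips. The two bounds follow from Lemma \ref{lemZ}, (\ref{weyl}) and (\ref{quasi}) on moving the contour to \(\Re s=-1/2+\epsilon\) and \(\Re s=-1/8+\epsilon\) respectively. The only pole of \(\tilde\eta\) is at \(s=0\), with residue \(1\). So the same argument shows \(\sum_{M\leq M_0}\mathfrak S_M(n)=Z_n(0)+\mathcal O_n(M_0^{-1/4})\), and we let \(M_0\to\infty\).
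\end{proof}

\subsection{Exponential Sums}
Let \(f\) be a smooth real function on an interval \(I\subset[Y,2Y]\), where \(Y\gg1\). If \(|f''|\asymp\mu\) on \(I\), the second derivative test \cite[Theorem 2.2]{gk} gives
\begin{equation}\label{second}
\sum_{y\in I}e(f(y))\ll Y\mu^{1/2}+\mu^{-1/2}.
\end{equation}
We also need the classical exponent pair \(BA^3B(0,1)=(11/30,8/15)\), in the following form (see \cite[Chapter 3]{gk}).

\begin{lemma}\label{lempair}
There are absolute constants \(J\) and \(\epsilon_0>0\) with the following property. Let \(C\neq0\), put \(g(y)=Cy^{-1/3}\) and \(L=|C|Y^{-1/3}\), and suppose that \(|f^{(j+1)}-g^{(j)}|\leq\epsilon_0|g^{(j)}|\) on \(I\) for \(0\leq j\leq J\). Then
\[\sum_{y\in I}e(f(y))\ll L^{11/30}Y^{8/15}+L^{-1}.\]
\end{lemma}

\section{The Error Term: Proof of Theorems \ref{thm1} and \ref{thm2}}\label{secerror}

\subsection{Smoothing}
We first reduce the problem to the sums
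\[\mathcal T(H,M)\coloneqq\sum_{n\in\mathbb Z}\mathfrak S_M(n)\hat\psi\Big(\frac{n-x}H\Big).\]

\begin{lemma}\label{lemsmooth}
We have
\[E(R)\ll R^{5/4}+R^{1+\epsilon}\max_{H\leq R^{3/4},\ M\leq R^4}|\mathcal T(H,M)|.\]
\end{lemma}

\begin{proof}
Put \(\Phi_H(u)=\int_{(u-x)/H}^\infty\hat\eta(t)dt\). This differs from the indicator function of \(u\leq x\) by \(\mathcal O((1+|u-x|/H)^{-10})\). Comparing derivatives shows
\[\Phi_H(u)-\Phi_{2H}(u)=\hat\psi\Big(\frac{u-x}H\Big).\]
Let \(H_0\) be the largest power of two not exceeding \(R^{3/4}\). Since \(r_3(n)\ll n^{1/2+\epsilon}\), we obtain
\begin{equation}\label{telescope}
\sum_{0\leq n\leq x}r_3(n)=\sum_{n\geq0}r_3(n)\Phi_{H_0}(n)+\sum_{H<H_0}\sum_{n\geq0}r_3(n)\hat\psi\Big(\frac{n-x}H\Big)+\mathcal O(R^{1+\epsilon}).
\end{equation}

The first sum on the right is \(\sum_{v\in\mathbb Z^3}\Phi_{H_0}(|v|^2)\), to which we apply Poisson summation. As \(\hat\eta\) is even with integral \(1\), the zero frequency is
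\[\frac{4\pi}3\int_{\mathbb R}\hat\eta(t)\max(0,x+H_0t)^{3/2}dt=\frac{4\pi}3R^3+\mathcal O(H_0^2/R).\]
For \(j\geq1\), the \(j\)th derivative of the odd function \(r\Phi_{H_0}(r^2)\) has \(L^1\) norm \(\mathcal O_j(R(R/H_0)^{j-1})\). Integrating by parts once or three times, a frequency \(\xi\neq0\) contributes
\[\frac2{|\xi|}\int_0^\infty r\Phi_{H_0}(r^2)\sin(2\pi r|\xi|)dr\ll\frac R{|\xi|^2}\Big(1+\frac{H_0|\xi|}R\Big)^{-2}.\]
The sum over \(\xi\neq0\) is \(\mathcal O(R^2/H_0)=\mathcal O(R^{5/4})\).

In the remaining sums in (\ref{telescope}) we insert Lemma \ref{lempieces}. Replacing \(\sqrt n\) by \(R\) costs \(\mathcal O(H^2R^{-1+\epsilon})\), and discarding \(M>R^4\) costs \(\mathcal O(HR^{-2/3+\epsilon})\). The terms \(n\leq0\) of \(\mathcal T(H,M)\) are negligible, because \(\mathfrak S_M(n)\ll M^{1/2}\) and \(\hat\psi\) decays rapidly. Hence
\[\sum_{n\geq0}r_3(n)\hat\psi\Big(\frac{n-x}H\Big)=2\pi R\sum_{M\leq R^4}\mathcal T(H,M)+\mathcal O(R),\]
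and the lemma follows.
\end{proof}

\begin{remark}
From now on we assume \(H\leq R^{3/4}\) and \(M\leq R^4\), and write
\[\mathcal T=\mathcal T(H,M),\qquad Q=16M/H,\qquad N=R^2/H^2.\]
\end{remark}

\subsection{A Vorono\"i Transformation}
We open \(\mathfrak S_M(n)\), replace \(a\) by \(-a\), and apply Poisson summation in \(n\). This gives a sum over all rationals \(\theta\), in which the terms \(\pm\theta\) are complex conjugates. Thus \(\mathcal T=2\Re\mathcal T^+\), where
\begin{equation}\label{primal}
\mathcal T^+=H\sum_{\theta\in\mathbb Q,\ \theta>0}\overline{\gamma(\theta)}^3V\Big(\frac{\Delta(\theta)}M\Big)\psi(H\theta)e(x\theta).
\end{equation}
For \(s\in\mathbb C\), define
\[w_s(u)=e(-3/8)(2u)^{-3/2-s}\psi\Big(\frac1{4u}\Big)\quad\text{and}\quad G_s(\rho)=w_s\Big(\frac\rho H\Big)e\Big(\frac x{4\rho}\Big)\]
for positive arguments, and extend these by zero. Then \(w_s\) is smooth and supported in \([1/8,1/2]\). The reciprocity law (\ref{recip}) turns (\ref{primal}) into
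\begin{equation}\label{dual}
\mathcal T^+=H^{-1/2}\sum_{\rho\in\mathbb Q}\gamma(\rho)^3V\Big(\frac{2\rho\Delta(\rho)}M\Big)G_0(\rho).
\end{equation}
Every non-zero term here has \(Q/32\leq\Delta(\rho)\leq Q/2\), so \(\rho\) has denominator at most \(Q\). In particular \(\mathcal T=0\) unless \(Q\geq2\), which we henceforth assume.

\begin{lemma}\label{lemeasy}
We have the following estimates.
\begin{enumerate}[label=(\roman*)]
\item\label{b1} \(\mathcal T\ll(HQ)^{1/2}\).
\item\label{b2} \(\mathcal T\ll R^{1/3+\epsilon}(H/Q)^{1/2}\).
\item\label{b3} \(\mathcal T\ll R^\epsilon(N/Q)^{1/2}\).
\item\label{b4} \(\mathcal T\ll R^\epsilon(H^{1/2}Q^{1/4}+H^{1/4}Q^{1/2})\).
\item\label{b5} Using (\ref{quasi}), \(\mathcal T\ll R^\epsilon H^{7/8}Q^{-1/8}\).
\end{enumerate}
\end{lemma}

\begin{proof}
The sum in (\ref{dual}) has \(\mathcal O(HQ^2)\) terms, each of size \(\mathcal O(Q^{-3/2})\). This gives \ref{b1}. Parts \ref{b2} and \ref{b5} follow from Lemma \ref{lempieces} on summing trivially over \(n\).

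For \ref{b3}, we apply Mellin inversion to \(V\) in (\ref{dual}), and Poisson summation to each class of \(\rho\) modulo \(1\). This yields
\[\mathcal T^+=\frac{H^{-1/2}}{2\pi i}\int_{(1)}\tilde V(s)\Big(\frac MH\Big)^s\sum_{n\in\mathbb Z}Z_n(s)\hat G_s(-n)ds.\]
The phase in \(\hat G_s(-n)\) is \(x/(4\rho)+n\rho\), and \(N\leq x/(4\rho^2)\leq16N\) on the support of \(G_s\). Since \(HN\geq R\), repeated integration by parts shows that the terms with \(n\notin[N/2,32N]\) contribute \(\mathcal O(R^{-10})\). For the other terms we move the contour to \(\Re s=-1/2+\epsilon\). On this line, the second derivative test for integrals gives \(\hat G_s(-n)\ll(1+|s|)(H/N)^{1/2}\). Writing \(n\) as \(f^2\) times a squarefree number, Lemma \ref{lemZ}, (\ref{fourth}) and H\"older's inequality give
\[\sum_{1\leq n\leq32N}|Z_n(s)|\ll N^\epsilon\sum_{f^2\leq32N}\ \sum_{\chi\in\mathcal C(128N/f^2)}|L(1+s,\chi)|\ll N^{1+\epsilon}(1+|s|).\]
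This proves \ref{b3}.

Part \ref{b4} is an application of the large sieve in the spirit of \cite{hbsphere}. In (\ref{primal}) we have \(\theta=a/q\) with \(M/2\leq q\leq4M\) and \(1\leq a\leq Q\). Write \(q=2^vq_1q_2^2\), where \(q_1\) is squarefree and \(q_1q_2\) is odd. By (\ref{gauss}) and quadratic reciprocity, the sum over \(a\) for fixed \(q\) has the form
\[q^{-3/2}\sum_{\substack{a\leq Q\\(a,q_2)=1}}c_q(a)\Big(\frac a{q_1}\Big)\psi\Big(\frac{Ha}q\Big)e\Big(\frac{xa}q\Big),\]
where \(c_q\) is bounded and has period \(8\). We detect \((a,q_2)=1\) by M\"obius inversion and additive characters, and expand \(c_q\) and \(\psi\) by Fourier inversion. The sum is then seen to be \(\ll q^{-3/2}\tau(q)\mathcal M(q_1)\), where
\[\mathcal M(q_1)=\max_\alpha|P(q_1,\alpha)|,\qquad P(q_1,\alpha)=\sum_{a\leq Q}\Big(\frac a{q_1}\Big)e(\alpha a).\]
Since \(P^2\) is a trigonometric polynomial with at most \(2Q\) terms, \(\mathcal M(q_1)^4\leq2Q\int_0^1|P(q_1,\alpha)|^4d\alpha\). For fixed \(\alpha\), we may also view \(P^2\) as a character sum of length \(Q^2\) with divisor-bounded coefficients. So (\ref{sieve}) shows
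\[\sum_{q_1\leq4M}\mathcal M(q_1)^4\ll R^\epsilon Q^3(M+Q^2),\]
the term \(q_1=1\) being at most \(Q^4\). Each \(q_1\) arises from \(\mathcal O((M/q_1)^{1/2})\) values of \(q\). By H\"older's inequality,
\[\mathcal T^+\ll R^\epsilon HM^{-3/2}M^{3/4}\big(Q^3(M+Q^2)\big)^{1/4}\ll R^\epsilon H^{1/4}(HQ+Q^2)^{1/4},\]
which is \ref{b4}.
\end{proof}

\subsection{Completion of the Proof}
The ranges left open by Lemma \ref{lemeasy} are covered by the following mean square estimate. Let \(w\) be smooth and supported in \([1/8,1/2]\), with \(|w^{(j)}|\leq1\) for \(0\leq j\leq3\). Put
\begin{equation}\label{Wdef}
G(\rho)=w\Big(\frac\rho H\Big)e\Big(\frac x{4\rho}\Big)\quad\text{and}\quad W(\rho)=\sum_{j\in\mathbb Z}G(\rho+j).
\end{equation}

\begin{lemma}\label{lemkey}
There is an absolute constant \(c_0>0\) for which the following holds. Let \(A\leq c_0H\) and \(\Lambda\leq H\) be positive integers, such that
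\begin{equation}\label{side}
\Lambda=1\quad\text{or}\quad\Lambda^4(H^2+A^3)\leq N.
\end{equation}
Then
\[\sum_{q\leq Q}\sum_{a\Mod q}\Big|W\Big(\frac aq\Big)\Big|^2\ll R^\epsilon\frac{Q^2H^2\Lambda}A(1+\Xi_1+\Xi_2)^{1/2},\]
where
\[\Xi_1=\frac{NA^2}{Q^2H^2\Lambda^3}\quad\text{and}\quad\Xi_2=\frac{N^{8/15}A^{38/15}}{Q^2(H\Lambda)^{7/6}}.\]
\end{lemma}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2}, assuming Lemma \ref{lemkey}]
Restrict (\ref{dual}) to \(Q/32\leq\Delta(\rho)\leq Q/2\), and apply Mellin inversion to \(V\) on the line \(\Re s=0\). Since \(\gamma\) and \(\Delta\) have period \(1\), we find
\[\mathcal T\ll H^{-1/2}Q^{-3/2}\int_{\mathbb R}|\tilde V(it)|\sum_{q\leq Q}\sum_{a\Mod q}\Big|\sum_{j\in\mathbb Z}G_{it}\Big(\frac aq+j\Big)\Big|dt.\]
We have \(w_{it}^{(j)}\ll(1+|t|)^3\) for \(j\leq3\). So the Cauchy--Schwarz inequality and Lemma \ref{lemkey} give
\begin{equation}\label{newbound}
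\mathcal T\ll R^\epsilon\Big(\frac{HQ\Lambda}A\Big)^{1/2}(1+\Xi_1+\Xi_2)^{1/4}.
\end{equation}

Let \(\beta=3/10\) for Theorem \ref{thm1}, and \(\beta=121/414\) for Theorem \ref{thm2}. By Lemma \ref{lemsmooth}, it suffices to prove \(\mathcal T\ll R^{\beta+\epsilon}\). Write \(H=R^h\) and \(Q=R^k\). Parts \ref{b1}--\ref{b4} of Lemma \ref{lemeasy} give this bound unless all of the following hold:
\begin{gather}
h+k>2\beta,\label{c1}\\
k-h<2/3-2\beta,\label{c2}\\
k+2h<2-2\beta,\label{c3}\\
\max(2h+k,\,h+2k)>4\beta.\label{c4}
\end{gather}
For Theorem \ref{thm2}, part \ref{b5} allows us to assume also that
\begin{equation}\label{c5}
k-7h<-8\beta.
\end{equation}
Combining (\ref{c4}) with (\ref{c2}) in the first case, and with (\ref{c5}) in the second, we obtain
\begin{equation}\label{hlower}
h>16/45\ \text{ if }\beta=3/10,\qquad h>4\beta/3\ \text{ if }\beta=121/414.
\end{equation}

Now choose \(\Lambda=\lceil R^\ell\rceil\) and \(A=\lceil R^a\rceil\), where
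\[\ell=\max(0,\,2-2h-4\beta)\quad\text{and}\quad a=h+k+\ell-2\beta.\]
We check the hypotheses of Lemma \ref{lemkey}. By (\ref{c1}), \(a>\ell\geq0\). If \(\ell=0\), then (\ref{c2}) and (\ref{c3}) imply \(k<10/9-2\beta\), so \(h-a>4\beta-10/9>1/20\). If \(\ell>0\), then (\ref{c2}) implies \(a<8/3-8\beta\), and (\ref{hlower}) again gives \(h-a>1/20\). Thus \(\Lambda\leq A\leq c_0H\) for large \(R\). When \(\ell>0\), it also follows from (\ref{hlower}) that
\begin{align*}
4\ell+2h-(2-2h)&=6-4h-16\beta<-1/5,\\
4\ell+3a-(2-2h)&<14-6h-40\beta<-1/40.
\end{align*}
This verifies (\ref{side}).

With these choices, \(HQ\Lambda/A\asymp R^{2\beta}\) and \(\Xi_1\asymp R^{2-2h-4\beta-\ell}\leq1\). Moreover \(\Xi_2\asymp R^{\kappa/30}\), where
\[\kappa=9h+16k+41\ell+32-152\beta.\]
In view of (\ref{newbound}), it remains to show \(\kappa\leq0\). If \(\ell=0\), then (\ref{c2}) and (\ref{c3}) give
\[\kappa=\frac{23}3(k-h)+\frac{25}3(k+2h)+32-152\beta<\frac{484}9-184\beta\leq0,\]
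since \(\beta\geq121/414\). If \(\ell>0\), then \(\kappa=16k-73h+114-316\beta\). For \(\beta=3/10\), we use (\ref{c2}) and (\ref{hlower}) to get
\[\kappa=16(k-h)-57h+\frac{96}5<\frac{16}{15}-\frac{304}{15}+\frac{96}5=0.\]
For \(\beta=121/414\), we use (\ref{c2}) and (\ref{c5}) to get
\[\kappa=\frac{13}2(k-h)+\frac{19}2(k-7h)+114-316\beta<\frac{355}3-405\beta<0,\]
as \(121/414>71/243\). Both theorems follow.
\end{proof}

\section{The Mean Square: Proof of Lemma \ref{lemkey}}\label{secfarey}

Denote the sum in Lemma \ref{lemkey} by \(\mathcal W\). The hypotheses of that lemma are in force throughout this section.

\subsection{Poisson Summation}
For an integer \(d\) and real \(y\), set
\[I_d(y)=\int_{\mathbb R}G(\rho-d)\overline{G(\rho+d)}e(y\rho)d\rho.\]

\begin{lemma}\label{lemsplit}
We have
\[\mathcal W\ll\frac H{A\Lambda}\Big(Q^2\Lambda^2H+\sum_D|(\mathrm{OD})_D|\Big),\]
where \(D<A\) runs over powers of two, and
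\[(\mathrm{OD})_D=\sum_{\substack{D\leq d<2D\\d<A}}\Big(1-\frac dA\Big)\sum_{\Lambda\leq l<2\Lambda}\sum_{q\leq Q}ql\sum_{\nu\in\mathbb Z}I_d(ql\nu).\]
\end{lemma}

\begin{proof}
Every fraction \(a/q\) occurs among the fractions \(b/(ql)\). By positivity,
\begin{equation}\label{inflate}
\mathcal W\leq\frac1\Lambda\sum_{\Lambda\leq l<2\Lambda}\sum_{q\leq Q}\sum_{b\Mod{ql}}\Big|W\Big(\frac b{ql}\Big)\Big|^2.
\end{equation}
Next, \(AW(\rho)=\sum_j\sum_{1\leq i\leq A}G(\rho+j+2i)\), where only \(\mathcal O(H)\) values of \(j\) contribute. The Cauchy--Schwarz inequality therefore gives
\[|W(\rho)|^2\ll\frac HA\sum_{|d|<A}\Big(1-\frac{|d|}A\Big)\sum_{j\in\mathbb Z}G(\rho+j-d)\overline{G(\rho+j+d)}.\]
Insert this in (\ref{inflate}). The sums over \(b\) and \(j\) combine to give
\[\sum_{m\in\mathbb Z}G\Big(\frac m{ql}-d\Big)\overline{G\Big(\frac m{ql}+d\Big)}.\]
This is \(\mathcal O(qlH)\) when \(d=0\), and equals \(ql\sum_\nu I_d(ql\nu)\) by Poisson summation. The terms \(\pm d\) are complex conjugates, so the lemma follows.
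\end{proof}

\subsection{The Off-Diagonal Terms}
Fix \(D<A\), let \(D\leq d<2D\), and set
\[Y=\frac{ND}{H\Lambda}\quad\text{and}\quad\mathcal Y=[2Y,2^{11}Y].\]
The integrand of \(I_d(y)\) is supported in \([H/8,H/2]\), and its phase is \(\phi_d(\rho)+y\rho\), where
\begin{equation}\label{phidef}
\phi_d(\rho)=\frac{xd}{2(\rho^2-d^2)},\qquad-\phi_d'(\rho)=\frac{xd\rho}{(\rho^2-d^2)^2}.
\end{equation}
For \(y>0\), let \(\rho_d(y)\) be the unique solution \(\rho>d\) of \(-\phi_d'(\rho)=y\), and put
\begin{equation}\label{Omegadef}
\Omega_d(y)=\phi_d(\rho_d(y))+y\rho_d(y),\quad\text{so that}\quad\Omega_d'(y)=\rho_d(y).
\end{equation}
We bound the off-diagonal in terms of
\begin{equation}\label{Sdef}
\mathcal S_D=\sum_{D\leq d,d'<2D}\ \sum_{\Lambda\leq l,l'<2\Lambda}\max_{I\subset\mathcal Y}\Big|\sum_{y\in I}e\big(\Omega_d(ly)-\Omega_{d'}(l'y)\big)\Big|,
\end{equation}
where \(I\) runs over intervals and \(y\) over integers.

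\begin{lemma}\label{lemOD}
We have
\[(\mathrm{OD})_D\ll R^\epsilon\big(Q^2\Lambda^2H+Q(\Lambda H\mathcal S_D)^{1/2}\big).\]
\end{lemma}

\begin{proof}
If \(c_0\) is small enough, then \(8\Lambda Y\leq-\phi_d'(\rho)\leq1536\Lambda Y\) on \([H/8,H/2]\). When \(q\nu\notin\mathcal Y\), we have \(ql\nu<4\Lambda Y\) or \(ql\nu>2048\Lambda Y\). Three integrations by parts then show
\[I_d(ql\nu)\ll H(ND+Hql|\nu|)^{-3},\]
so these terms contribute \(\mathcal O(Q^2\Lambda^2H)\) in total.

For \(y\in\mathcal Y\) we have \(\rho_d(ly)\asymp H\). As a function of \(\rho/H\) on a fixed compact interval, the phase \(\phi_d/(ND)\) has bounded derivatives and second derivative \(\asymp1\). The stationary phase formula \cite[Theorem 7.7.5]{hormander} therefore gives
\begin{equation}\label{stat}
I_d(ly)=b_d(ly)e(\Omega_d(ly))+\mathcal O\Big(\frac H{ND}\Big),
\end{equation}
where
\[b_d(ly)=e(1/8)\,w\Big(\frac{\rho-d}H\Big)\overline{w\Big(\frac{\rho+d}H\Big)}\phi_d''(\rho)^{-1/2}\Big|_{\rho=\rho_d(ly)}.\]
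Since \(\rho_d\) is monotonic, the supremum and total variation of \(b_d(ly)\) on \(\mathcal Y\) are \(\mathcal O(H(ND)^{-1/2})\).

We now merge \(q\) and \(\nu\) into the single variable \(y=q\nu\in\mathcal Y\), which carries a weight at most \(Q\tau(y)\ll R^\epsilon Q\). The interval \(\mathcal Y\) contains \(\mathcal O(Y)\) integers. So the error term in (\ref{stat}) contributes \(\mathcal O(R^\epsilon QD\Lambda)\), which is acceptable. The main term contributes
\[\ll R^\epsilon Q\sum_{y\in\mathcal Y}\Big|\sum_{d,l}\Big(1-\frac dA\Big)l\,b_d(ly)e(\Omega_d(ly))\Big|.\]
Apply the Cauchy--Schwarz inequality in \(y\), expand the square, and remove the amplitudes by partial summation. The result is
\[\ll R^\epsilon Q\Big(Y\cdot\frac{\Lambda^2H^2}{ND}\cdot\mathcal S_D\Big)^{1/2}=R^\epsilon Q(\Lambda H\mathcal S_D)^{1/2}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemkey}]
Lemma \ref{lemphase} below shows that for every \(D<A\),
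\[\mathcal S_D\ll R^\epsilon\Big(\frac{NA^2}H+A^2\Lambda^2(H\Lambda)^{11/30}\Big(\frac{NA}{H\Lambda}\Big)^{8/15}\Big)=R^\epsilon Q^2\Lambda^3H(\Xi_1+\Xi_2).\]
By Lemma \ref{lemOD}, it follows that \((\mathrm{OD})_D\ll R^\epsilon Q^2\Lambda^2H(1+\Xi_1+\Xi_2)^{1/2}\). Inserting this in Lemma \ref{lemsplit} completes the proof.
\end{proof}

\appendix

\section{The Phase Function}\label{appphase}

Here we estimate the sum (\ref{Sdef}), keeping the notation and hypotheses of Section \ref{secfarey}. To a first approximation, \(\Omega_d(ly)\) is a constant multiple of \((xdl^2y^2)^{1/3}\). The next term in its expansion is too large to ignore, and it governs the sum when \(dl^2\) is close to \(d'l'^2\).

By the implicit function theorem, the equation \(p^3(1-z/p^2)^2=1\) has a solution
\[p(z)=\sum_{i\geq0}p_iz^i=1+\frac23z+\cdots,\]
holomorphic near \(z=0\). It follows from (\ref{phidef}) and (\ref{Omegadef}) that
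\begin{equation}\label{expansion}
\frac{\partial}{\partial y}\Omega_d(ly)=Uy^{-1/3}p(Zy^{2/3}),\quad\text{where }U=(xdl^2)^{1/3}\text{ and }Z=\Big(\frac{dl}U\Big)^2.
\end{equation}
Set \(\omega=(D/H)^2\leq c_0^2\). For \(y\in\mathcal Y\), we have
\begin{equation}\label{sizes}
Uy^{-1/3}\asymp H\Lambda\quad\text{and}\quad Zy^{2/3}\asymp\omega.
\end{equation}
Let \(U'\) and \(Z'\) be the corresponding quantities for \(d'\) and \(l'\). Writing
\[\delta=\log\frac{dl^2}{d'l'^2}\quad\text{and}\quad\lambda=\log\frac l{l'},\]
we see that \(\delta,\lambda\ll1\), and
\begin{equation}\label{ratios}
\log\frac U{U'}=\frac\delta3,\qquad\log\frac Z{Z'}=\frac{4\delta}3-2\lambda.
\end{equation}

\begin{lemma}\label{lemphase}
If \(c_0\) is sufficiently small, then
\[\mathcal S_D\ll\Big(\frac{ND^2}H+D^2\Lambda^2(H\Lambda)^{11/30}Y^{8/15}\Big)\log R.\]
\end{lemma}

\begin{proof}
We may assume \(Y\geq2^{-11}\), as otherwise \(\mathcal S_D=0\). Any contribution of size \(\mathcal O(D^2\Lambda^2\log R)\) is then acceptable. Write \(f(y)=\Omega_d(ly)-\Omega_{d'}(l'y)\), and split \(I\) into \(\mathcal O(1)\) dyadic pieces. Let \(C_1\) be a large absolute constant, and take \(c_0\) so small that \(C_1c_0^2\leq1\). We divide the quadruples \((d,l,d',l')\) into three classes.

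\emph{The case \(d=d'\) and \(l=l'\).} These terms contribute \(\mathcal O(D\Lambda Y)=\mathcal O(ND^2/H)\).

\emph{The case \(|\delta|>C_1\omega|\lambda|\).} By (\ref{expansion}),
\[f'(y)-(U-U')y^{-1/3}=\sum_{i\geq1}p_i(UZ^i-U'Z'^i)y^{(2i-1)/3}.\]
By (\ref{sizes}) and (\ref{ratios}), the \(j\)th derivative of the right-hand side is
\[\ll_j\omega(|\delta|+|\lambda|)Uy^{-1/3-j}\ll_j(\omega+C_1^{-1})|U-U'|y^{-1/3-j}.\]
Thus, once \(C_1\) is large enough, Lemma \ref{lempair} applies with \(L\asymp H\Lambda|\delta|\). It gives
\[\sum_{y\in I}e(f(y))\ll(H\Lambda)^{11/30}Y^{8/15}+\frac1{H\Lambda|\delta|}.\]
The first term is acceptable. For the second, note that \(dl^2\) and \(d'l'^2\) are distinct integers, so \(|\delta|\gg(D\Lambda^2)^{-1}\). For fixed \(d,l,l'\), the values of \(\delta\) are at least \(1/(2D)\) apart. Hence \(\sum_{d'}|\delta|^{-1}\ll D\Lambda^2\log R\), and the total contribution is \(\mathcal O(D^2\Lambda^3H^{-1}\log R)\). This is acceptable because \(\Lambda\leq H\).

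\emph{The case \(l\neq l'\) and \(|\delta|\leq C_1\omega|\lambda|\).} This occurs only if \(\Lambda>1\). Put \(r(z)=p(z)-2zp'(z)=1-2z/3+\cdots\). Differentiating (\ref{expansion}) gives
\[f''(y)=-\frac13y^{-4/3}\big(Ur(Zy^{2/3})-U'r(Z'y^{2/3})\big).\]
Since \(H\Lambda Y=ND\), it follows that
\[|f''(y)|\asymp\frac{ND}{Y^2}|\Theta(y)|,\quad\text{where }\Theta(y)=\frac\delta3+\log r(Zy^{2/3})-\log r(Z'y^{2/3})\ll\omega.\]
We have \(|\delta|\leq|\lambda|\), so (\ref{ratios}) shows \(|\log(Z/Z')|\geq2|\lambda|/3\gg1/\Lambda\). The function \(s(z)=zr'(z)/r(z)\) satisfies \(s'(z)=-2/3+\mathcal O(|z|)\). Therefore
\[|y\Theta'(y)|=\frac23\big|s(Zy^{2/3})-s(Z'y^{2/3})\big|\gg\frac\omega\Lambda,\]
and in particular \(\Theta\) is monotonic on \(\mathcal Y\).

Set \(\mu=(\omega/\Lambda)^{2/3}(ND)^{-1/3}\). There are \(\mathcal O(1+Y\mu\Lambda/\omega)\) integers \(y\in\mathcal Y\) with \(|\Theta(y)|\leq\mu\). The rest of \(I\) splits into \(\mathcal O(\log R)\) intervals, on each of which \(|\Theta|\) varies by at most a factor of \(2\). Applying (\ref{second}) on each of them, we obtain
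\[\sum_{y\in I}e(f(y))\ll\Big(1+(ND\omega)^{1/2}+Y\Big(\frac\Lambda{ND\omega}\Big)^{1/3}\Big)\log R.\]
There are at most \(D^2\Lambda^2\) quadruples, so this case contributes
\[\ll\Big(D^2\Lambda^2+\frac{ND^2}H\Big(\frac{\Lambda^4D^3}N\Big)^{1/2}+\frac{ND^2}H\Big(\frac{\Lambda^4H^2}N\Big)^{1/3}\Big)\log R.\]
This is acceptable by (\ref{side}), and the lemma is proved.
\end{proof}

\end{document}
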